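\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,xspace}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Definition,sibling=theorem]{definition}
\declaretheorem[name=Question]{question}

\newcommand{\cls}[1]{\textsf{\upshape #1}}
\newcommand{\TFNP}{\cls{TFNP}\xspace}
\newcommand{\PWPP}{\cls{PWPP}\xspace}
\newcommand{\PPP}{\cls{PPP}\xspace}
\newcommand{\FP}{\cls{FP}\xspace}
\newcommand{\ramsey}{\textsc{Ramsey}\xspace}
\newcommand{\B}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\poly}{\mathrm{poly}}

\title{On Multi-Collisions and Ramsey\\ in a World Without Collision Resistance}
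\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We construct an oracle relative to which a collision of every compressing circuit can be found in polynomial time, while $t$-multi-collision resistant hash functions exist for every $t(n)\to\infty$. This realizes the world \emph{Minihash} of Komargodski, Naor, and Yogev. The condition on $t$ is optimal: for every constant $t$, Buzek and Tessaro derived infinitely-often collision resistance from $t$-multi-collision resistance. Earlier separations applied only to black-box constructions, a model that does not capture their argument. Relative to the same oracle, $\PWPP=\FP$ and the \TFNP problem \ramsey is hard on average for polynomial-size circuits. More generally, for each function $r$ we give an oracle under which $t$-collisions are easy to find when $t(n)\le r(\poly(n))^{O(1)}$, and hard when $t$ exceeds every such bound. The proofs rest on a H\"older-type inequality for nested collision samplers, which yields a Chernoff bound for the algorithms that use them.
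\end{abstract}

\section{Introduction}

A circuit with fewer output bits than input bits has a collision, but the pigeonhole principle gives no hint about how to find one. This search problem defines the subclass \PWPP of \TFNP \cite{Pap94,Jer16}, and its average-case hardness gives collision resistant hash functions (CRH). A circuit that compresses a little more has a \emph{$t$-collision}: $t$ distinct inputs with the same output. Jain, Li, Robere, and Xun \cite{JLRX24} arranged the corresponding search problems into a hierarchy, the \emph{Pecking Order}. They used it to refute, in the black-box setting, the conjecture of Goldberg and Papadimitriou \cite{GP18} that \ramsey lies in \PPP. In cryptography, the hardness of finding $t$-collisions defines \emph{$t$-multi-collision resistant hash functions} ($t$-MCRH), which can replace CRH in many applications even when $t$ is a polynomial \cite{KNY18,BDRV18,BKP18}.

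Is finding many colliding inputs really harder than finding two? For black-box reductions the answer is yes. This was shown for deterministic many-one reductions in \cite{JLRX24}, and for cryptographic constructions by Mao and Zhang \cite{MZ25}. However, such results do not tell us what follows from an \emph{efficient} collision finder. An efficient algorithm is itself a circuit, so it can be asked for collisions in functions that call it as a subroutine.

This self-application defeats the black-box barrier. Komargodski and Yogev \cite{KY18} used it to obtain distributional collision resistance from $t$-MCRH for constant $t$. Rothblum and Vasudevan \cite{RV22} obtained CRH from sufficiently compressing $3$-MCRH and $4$-MCRH. Finally, Buzek and Tessaro \cite{BT24} obtained CRH from $t$-MCRH with linear compression for every constant $t$. (In all three results the new function is secure for infinitely many input lengths.) Thus, for constant $t$, the two assumptions essentially coincide despite their black-box separation.

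What remains is the case of growing $t$, which includes the polynomial values allowed in applications and those that arise from \ramsey. Komargodski, Naor, and Yogev \cite{KNY18} gave the name \emph{Minihash} to a world that has MCRH but no CRH.

\begin{question}\label{q:main}
Does multi-collision resistance for growing $t$ imply collision resistance, or is Minihash possible? Would a polynomial-time algorithm for \PWPP give one for \ramsey?
\end{question}

\subsection{Our Results}

Our main result is that Minihash exists relative to an oracle, as soon as $t$ is allowed to grow at all.

\begin{restatable}{theorem}{minihash}\label{thm:minihash}
There is an oracle relative to which both of the following hold.
\begin{enumerate}
\item $\PWPP=\FP$, and a random collision of any circuit can be sampled in polynomial time. Hence there is no CRH and no distributional CRH, even with infinitely-often security.
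\item For every $t(n)\to\infty$ there is a $t$-MCRH secure against polynomial-size circuits. Its input length can be any polynomial $m(n)\ge n+\log t(n)$, where $n$ is the output length.
\end{enumerate}
\end{restatable}

Every algorithm and circuit in this statement has access to the whole oracle. In particular, a candidate CRH may call the collision finder. The arguments of \cite{KY18,RV22,BT24} use an attacker only by running it, so they relativize. Theorem~\ref{thm:minihash} therefore identifies the exact limit of relativizing techniques: they turn $t$-MCRH into CRH for every constant $t$, and for no $t$ that tends to infinity. An unrelativized version of the theorem would imply $\cls{P}\ne\cls{NP}$.

\subsubsection{The Pecking Order Relative to an Oracle}

Following \cite{JLRX24}, $t$-\PWPP is the class of problems reducible to finding a $t(n)$-collision in a circuit $[M]\to[N]$ of size $\poly(n)$, where $M\ge(t-1+c)N$ for a constant $c>0$. Thus $2\text{-}\PWPP=\PWPP$. Call a function $r$ \emph{admissible} if it is nondecreasing, $r(s)$ is computable in time $\poly(s)$, and $2\le r(s)\le\max\{2,s\}$. We can place the boundary between easy and hard at any admissible function.

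\begin{restatable}{theorem}{pecking}\label{thm:pecking}
For every admissible $r$ there is an oracle relative to which the following hold for all $t$.
\begin{enumerate}
\item If $t(n)\le r(n^a)^a$ for some constant $a$ and all $n$, then $t\text{-}\PWPP=\FP$.
\item A $t$-MCRH exists if and only if, for every constant $a$, we have $t(n)\ge r(n^a)^a$ for all large $n$.
\end{enumerate}
\end{restatable}

Theorem~\ref{thm:minihash} comes from the case $r=2$. For another example, $r(s)\approx\log s$ gives a world in which all polylogarithmic collisions are easy to find and all larger ones are hard.

\subsubsection{Ramsey and the Pecking Order}

In \ramsey we are given a circuit describing a graph on $2^m$ vertices, and must find a clique or an independent set of size $m/2$. The second half of Question~\ref{q:main} also has a negative answer relative to an oracle.

\begin{restatable}{theorem}{ramseyhard}\label{thm:ramsey}
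For every admissible $r(s)=s^{o(1)}$ there is an oracle relative to which $r\text{-}\PWPP=\FP$, while some efficiently samplable distribution of \ramsey instances is solved by polynomial-size circuits with only negligible probability.
\end{restatable}

\subsubsection{Stronger Assumptions and Other Primitives}

The multi-collision resistance in our world is of the strongest kind in use: it includes the \emph{keyless} notion of Bitansky, Kalai, and Paneth \cite{BKP18}. The world also has constant-round statistically hiding commitments but no two-message ones, and it satisfies $\cls{SZK}\subseteq\cls{BPP}$. These consequences are in Section~\ref{sec:other}, where we also show that nearly exponential security does not help much.

\begin{restatable}{theorem}{subexp}\label{thm:subexp}
There is an oracle relative to which a random collision of any size-$s$ circuit can be sampled in time $2^{O(\log^2 s)}$, while there is an $n$-MCRH that, for every constant $\delta<1$ and all large $n$, circuits of size $2^{n^\delta}$ break with probability at most $2^{-n/2}$.
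\end{restatable}

\subsection{Our Techniques}

The oracle consists of a random function $H$ and Simon's collision sampler \cite{Sim98}. Given a circuit, the sampler returns a uniform input and a second uniform input with the same output. We allow the circuit to call the sampler, and we pad queries quadratically so that this recursion is well founded. A polynomial-size adversary then reaches only a constant number $D$ of nested levels.

The difficulty is that a sampled collision reveals more than the values of $H$ read by its two inputs. Its probability depends on the size of a fiber, which is a global property of $H$ and of all the lower samplers. We make no attempt to describe $H$ conditioned on this information. Instead, we compare two \emph{fixed} functions $H$ and $H'$. Consider a collision whose computations avoid the points where $H$ and $H'$ differ. It is still a collision under $H'$, but it may be less likely, because its fiber may have grown. The fibers cannot all grow, since their total size is fixed. This leads to an inequality of the form
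\[
\Pr_H[\,\mathcal E\text{ occurs and no changed point is read}\,]\ \le\ \Pr_{H'}[\mathcal E]^{1/q}.
\]

We combine this inequality with \emph{sprinkling}. Suppose an execution reads at most $L$ points, and fix a hash value $v$. Obtain $H'$ from $H$ by planting fake preimages of $v$ at rate about $1/(2L)$. An execution under $H$ misses all of them with constant probability. Under $H'$, the sampler cannot tell genuine preimages from fake ones, so each preimage it meets is genuine with probability about $2L\cdot2^{-n}$. The inequality transfers this bound back to $H$: the chance of meeting $u$ preimages is at most $2(2L\cdot 2^{-n})^{u/q}$. This is strong enough for a union bound over all values and all adversaries.

To handle nesting, we treat the lowest level of samplers as part of the random function. The answers at this level have different distributions under $H$ and $H'$, and we must pay for their likelihood ratios. The sprinkling argument, applied to the remaining levels, bounds exactly this payment. So the comparison inequality and the tail bound are proved together, by induction on $D$.

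\subsection{Related Works}

\paragraph{Relationship with the work of Mao and Zhang \cite{MZ25}.}
This is the closest earlier result. They show that for constant $K$ there is no black-box construction of $K$-MCRH from $(K+1)$-MCRH, and none of distributional CRH from $3$-MCRH. The first statement answers a question from \cite{KNY18,JLRX24}; the separation originally claimed in \cite{KNY18} had a gap, as reported in \cite{JLRX24}. A black-box construction may call the given hash function but not the collision finder, so it involves a single level of samplers. By \cite{BT24}, their separation of CRH from $3$-MCRH has no relativizing counterpart. Ours is a relativizing separation in the sense of \cite{RTV04}, and it covers every $t(n)\to\infty$.

\paragraph{Relationship with separations in \TFNP.}
Black-box separations in the Pecking Order appear in \cite{JLRX24,BGS24}. Neither \PPP nor \PWPP is closed under black-box Turing reductions \cite{FGPR24,Hub26}, and Ghentiyala and Li \cite{GL25} study \TFNP problems whose circuits have oracle gates for other \TFNP problems. Fleming et al.\ \cite{FGG26} study \TFNP relative to a random oracle. The lower bound for \ramsey in \cite{JLRX24} is for deterministic many-one reductions in the worst case. Theorem~\ref{thm:ramsey} is an average-case bound that survives adaptivity, randomness, advice, and nesting. On the other hand, \cite{JLRX24} treats the tight pigeonhole classes such as \PPP, and we treat only the weak ones.

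\paragraph{Borrowed ideas.}
The sampler is due to Simon \cite{Sim98}; Haitner et al.\ \cite{HHRS15} developed an interactive version. Applying a collision sampler to itself (Lemma~\ref{lem:amplify}) follows \cite{KY18}. The derandomization in Lemma~\ref{lem:easy} is the argument of Bennett and Gill \cite{BG81}. The reduction to \ramsey is the graph-hash product of \cite{KNY19}, as extended in \cite{JLRX24}. Sprinkling is a standard device in random graph theory, and our tail bound has the same shape as the bound for read-$k$ families \cite{GLSS15}. To our knowledge, the comparison inequality and its use with sprinkling are new.

\subsection{Open Problems}

\begin{enumerate}
\item Is there an oracle with $\PPP=\FP$ relative to which MCRH exist? Our sampler needs collisions to be abundant, so it does not solve tight pigeonhole instances.
\item Our exponent for $D$ levels is $r^{2^D-1}$. Can it be improved to $r^{O(D)}$? This would give subexponential security in a world where $\PWPP=\FP$.
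\item Can \ramsey be hard on average in a world with no MCRH at all?
\item Does Theorem~\ref{thm:minihash} hold for quantum adversaries?
\end{enumerate}

\paragraph{Paper Organization.}
Section~\ref{sec:prelim} defines the oracle and proves its algorithmic properties. Section~\ref{sec:ramsey} derives the result on \ramsey from the main theorems. Section~\ref{sec:towers} proves the comparison inequality and can be read on its own after Definition~\ref{def:col}. Section~\ref{sec:structure} proves Theorems~\ref{thm:minihash} and~\ref{thm:pecking}, and Section~\ref{sec:other} treats other primitives.

\section{Preliminaries}\label{sec:prelim}

Logarithms are base $2$, and ``$\varepsilon$-close'' refers to total variation distance. Collision parameters $t(n)\ge2$ are polynomially bounded and computable in time $\poly(n)$.

\subsection{Oracles and Hash Functions}

Our oracles are functions on strings with polynomially bounded output length. Passing to the bit graph turns them into languages. The \emph{size} $|C|$ of an oracle circuit is the length of its binary description, which can be padded to any larger length. A circuit has at most $|C|$ input bits and output bits, and makes at most $|C|$ oracle calls, each on a string of length at most $|C|$. Relative to an oracle $\cO$, all algorithms, circuits, and instances may use $\cO$.

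\begin{definition}\label{def:col}
Let $g$ be a function on a finite nonempty set $X$. The \emph{collision distribution} $\Col_r(g)$ on $X^r$ draws $x_1$ uniformly from $X$, and then draws $x_2,\dots,x_r$ independently and uniformly from $g^{-1}(g(x_1))$. A tuple whose entries all map to $y$ thus has probability
\[
\frac{1}{|X|\cdot|g^{-1}(y)|^{r-1}}.
\]
\end{definition}

\begin{definition}
A \emph{$t$-MCRH} is a polynomial-time computable family $h_k:\B^{m(n)}\to\B^n$, with efficiently samplable keys $k$ and $m(n)\ge n+\log t(n)$, such that every polynomial-size circuit family, given $k$, outputs a $t(n)$-collision of $h_k$ with negligible probability. A \emph{CRH} is a $2$-MCRH. A \emph{distributional CRH} is a family for which it is infeasible, given $k$, to sample $\Col_2(h_k)$ to within some fixed inverse-polynomial distance.
\end{definition}

\subsection{The Oracle}

\begin{definition}\label{def:oracle}
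For admissible $r$, the random oracle $\cO_r$ has two kinds of entries.
\begin{description}
\item[Hash entries.] For strings $k,x$ with $|k|\ge1$, the value $H(k,x)$ is uniform in $\B^{|k|}$. We write $h_k(x)=H(k,x)$.
\item[Collision entries.] For an oracle circuit $C$ of size $s$ and a string $\rho\in\B^{2s^2}$, the value $\mathsf{Sample}(C,\rho)$ is drawn from $\Col_{r(s)}(C^{\cO_r})$.
\end{description}
Each entry uses its own independent randomness. The \emph{length} of an entry is the length of its query string, which is at least the total length of its arguments. Malformed queries return $0$.
\end{definition}

The function $C^{\cO_r}$ depends only on entries of length at most $s$, so the definition is sound by induction on length. All our claims about $\cO_r$ hold with probability $1$. There are countably many of them, so one oracle satisfies them all.

\subsection{Basic Properties of the Oracle}

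\begin{lemma}\label{lem:sample}
With probability $1$, for all but finitely many $C$, the distribution of $\mathsf{Sample}(C,\rho)$ over a uniform $\rho$ is $2^{-|C|}$-close to $\Col_{r(|C|)}(C^{\cO_r})$.
\end{lemma}

\begin{proof}
Fix $C$ of size $s\ge2$ and condition on the entries of length at most $s$. The distribution in question is the empirical distribution of $2^{2s^2}$ independent samples from a distribution with at most $2^{s^2}$ outcomes. By Cauchy--Schwarz, its expected distance from that distribution is at most $2^{-s^2/2}$. The distance therefore exceeds $2^{-s}$ with probability at most $2^{s-s^2/2}$. The sum of these bounds over all circuits converges, and the Borel--Cantelli lemma applies.
\end{proof}

The finitely many exceptions are avoided by padding, and we ignore them from now on.

\begin{lemma}\label{lem:amplify}
With probability $1$, for every constant $a\ge1$ there is a randomized polynomial-time oracle algorithm $A_a$ that, given $C$ of size $s$, samples $\Col_{r(s)^a}(C^{\cO_r})$ to within distance $\poly(s)2^{-s}$.
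\end{lemma}

\begin{proof}
The case $a=1$ is Lemma~\ref{lem:sample}. For the inductive step, write $r=r(s)$ and label each tuple by the value of $C$ on its first entry. Let $C'$ be a circuit of size at least $s$ that maps a coin string $\sigma$ to the label of $A_a(C;\sigma)$. The algorithm $A_{a+1}$ queries $\mathsf{Sample}(C',\rho)$ for a random $\rho$, keeps the first $r$ strings $\sigma_1,\dots,\sigma_r$, and concatenates the tuples $A_a(C;\sigma_i)$.

For a distribution $P$ on tuples, let $P^{[r]}$ draw a label according to $P$ and then $r$ independent tuples from $P$ conditioned on that label. If $P$ is the output distribution of $A_a$, then the output of $A_{a+1}$ is $2^{-s}$-close to $P^{[r]}$. If $Q=\Col_{r^a}(C^{\cO_r})$, then $Q^{[r]}=\Col_{r^{a+1}}(C^{\cO_r})$. Finally, suppose $P$ and $Q$ are $\varepsilon$-close. Their label distributions are then $\varepsilon$-close, and their conditional distributions are $2\varepsilon$-close on average over the label. Hence $P^{[r]}$ and $Q^{[r]}$ are $(2r+1)\varepsilon$-close.
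\end{proof}

\begin{lemma}\label{lem:easy}
With probability $1$, for all constants $a\ge1$ and $c>0$ there is a deterministic polynomial-time oracle algorithm for the following task. Given $1^n$, an integer $2\le t\le r(n^a)^a$, and an oracle circuit $[M]\to[N]$ with $M\ge(t-1+c)N$, find a $t$-collision.
\end{lemma}

\begin{proof}
Extend the circuit to all strings of length $\lceil\log M\rceil$ by sending the new inputs to a new output, and pad it to size at least $n^a$. At most $(t-1)N$ elements of $[M]$ lie in fibers of size less than $t$. So a uniform input lies in $[M]$ and in a fiber of size at least $t$ with probability at least $c/(2(t-1+c))$. In such a fiber, the expected number of uniform draws needed to see $t$ distinct elements is at most $t(1+\frac12+\dots+\frac1t)\le\frac34t^2$. Thus $t^2$ draws suffice with probability at least $1/4$. The algorithm $A_{2a}$ supplies this many draws. By repetition we obtain a randomized polynomial-time algorithm that fails with probability at most $4^{-\ell}$ on inputs of length $\ell$.

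It remains to remove the randomness. Fix any randomized oracle algorithm that, together with the check of its answer, runs in time $T=\poly(\ell)$. Use $H(1^{T+1},0)$ as its coins. This entry is independent of all entries of length at most $T$, and those entries determine which coin strings succeed. For each input, consider the event that random coins fail with probability at most $4^{-\ell}$ and these particular coins fail. This event has probability at most $4^{-\ell}$, and $\sum_\ell 2^\ell4^{-\ell}<\infty$. With probability $1$, then, each of the countably many algorithms has only finitely many such inputs. Their answers can be hard-wired.
\end{proof}

\section{Ramsey and the Pecking Order}\label{sec:ramsey}

In this section we assume Theorem~\ref{thm:pecking} in the form proved in Section~\ref{sec:structure}: the oracle is $\cO_r$, and the MCRH is the family $h_k$, with uniform $k\in\B^n$ and any polynomial input length.

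\ramseyhard*

\begin{proof}
The collapse is the first part of Theorem~\ref{thm:pecking}. Since $r(s)=s^{o(1)}$, the parameter $t(n)=n$ satisfies the condition in the second part. So the family $h_k$ on inputs of length $m=6n^2$ is an $n$-MCRH.

Let $G$ be the graph on $\B^n$ in which $y<y'$ are adjacent when the first bit of $H(1^n,yy')$ is $1$. Call a set \emph{homogeneous} if it is a clique or an independent set. The graph $G$ is uniformly random, so it has a homogeneous set of size $3n$ with probability at most $2^{3n^2+1-\binom{3n}{2}}$. These bounds are summable. Hence, with probability $1$, $G$ has no such set for all large $n$.

For a key $k$, let $G_k$ be the graph on $\B^m$ in which distinct $x,x'$ are adjacent when $h_k(x)$ and $h_k(x')$ are equal or adjacent in $G$. This graph has a polynomial-size oracle circuit. A solution to \ramsey on $G_k$ is a homogeneous set of size $3n^2$. Its image under $h_k$ is homogeneous in $G$, and so has fewer than $3n$ elements. The solution therefore contains an $n$-collision of $h_k$, which is easy to extract. Thus $G_k$, for uniform $k$, is a hard distribution.
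\end{proof}

\section{Towers of Collision Samplers}\label{sec:towers}

We now prove the main inequality in a finite decision-tree model.

\paragraph{Towers and traces.}

\begin{definition}
A \emph{tower} of height $D\ge0$ and arity $r\ge2$ has disjoint finite sets of variables $V_0,\dots,V_D$. The variables in $V_0$ form the \emph{base}, and each has a finite alphabet. Each $J\in V_j$ with $j\ge1$ comes with
\begin{itemize}
\item a finite nonempty set $X_J$ and an integer $2\le r_J\le r$;
\item for each $x\in X_J$, a decision tree $T_{J,x}$ over $V_0\cup\dots\cup V_{j-1}$ with labelled leaves.
\end{itemize}
The alphabet of $J$ is $X_J^{r_J}$. An assignment $\omega$ to the lower levels defines a function $g_J^\omega(x)=T_{J,x}(\omega)$ on $X_J$.

The \emph{random extension} of a base assignment $\alpha$ is built level by level. Given the assignment $\omega$ to the levels below $j$, the variables $J\in V_j$ are drawn independently from $\Col_{r_J}(g_J^\omega)$.
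\end{definition}

\begin{definition}
Consider a decision tree over all variables of a tower. A \emph{trace} is the partial assignment $\tau$ at one of its leaves, and $B(\tau)$ is the set of base variables that $\tau$ assigns. The tree is \emph{closed} if, whenever a trace gives the value $(x_1,\dots,x_{r_J})$ to a non-base variable $J$, it also contains a complete root-to-leaf path of each $T_{J,x_i}$.
\end{definition}

Any decision tree can be closed by appending the missing queries recursively. Given a closed tree, we write $\E_\alpha$ for the expectation over the trace $\tau$ reached on the random extension of $\alpha$. If $\nu=\prod_c\nu_c$ is a product distribution on base assignments, then $\E_\nu$ also averages over $\alpha\sim\nu$. We write $\tau_c$ for the value that $\tau$ gives to $c$.

\begin{definition}
For $q\ge1$, a tower is \emph{$q$-stable} if, for every closed tree, all base assignments $\alpha,\beta$, and every nonnegative function $f$ on traces,
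\[
\E_\alpha\bigl[f(\tau)\cdot\one\{\alpha\text{ and }\beta\text{ agree on }B(\tau)\}\bigr]\ \le\ \E_\beta\bigl[f(\tau)^q\bigr]^{1/q}.
\]
\end{definition}

By the monotonicity of norms, a $q$-stable tower is $q'$-stable for all $q'\ge q$.

\begin{theorem}[Comparison inequality]\label{thm:compare}
Every tower of height $D$ and arity $r$ is $r^{2^D-1}$-stable.
\end{theorem}

\paragraph{Consequences of stability.}
The next two lemmas hold for any closed tree over a $q$-stable tower. They are used both in the proof of Theorem~\ref{thm:compare} and in its application.

\begin{lemma}[Thinning]\label{lem:thin}
Let $\nu,\pi$ be product distributions on the base of a $q$-stable tower. Let $0\le m_c(z)\le\min\{\nu_c(z),\pi_c(z)\}$ for every base variable $c$ and value $z$. Then for every $f\ge0$,
\[
\E_\nu\Bigl[f(\tau)\prod_{c\in B(\tau)}\frac{m_c(\tau_c)}{\nu_c(\tau_c)}\Bigr]\ \le\ \E_\pi\Bigl[f(\tau)^q\prod_{c\in B(\tau)}\frac{m_c(\tau_c)}{\pi_c(\tau_c)}\Bigr]^{1/q}.
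\]
\end{lemma}

\begin{proof}
We sample $\alpha$, $\beta$, and a set $F$ of base variables, treating the variables $c$ independently. For each value $z$, with probability $m_c(z)$ we put $c$ in $F$ and set $\alpha_c=\beta_c=z$. With the remaining probability we leave $c$ out of $F$, and draw $\alpha_c$ and $\beta_c$ from the normalizations of $\nu_c-m_c$ and $\pi_c-m_c$. Then $\alpha\sim\nu$ and $\beta\sim\pi$, and the two agree on $F$.

Fix $(\alpha,\beta,F)$. Stability, applied to the function $f(\tau)\one\{B(\tau)\subseteq F\}$, gives
\[
\E_\alpha\bigl[f(\tau)\one\{B(\tau)\subseteq F\}\bigr]\le\E_\beta\bigl[f(\tau)^q\one\{B(\tau)\subseteq F\}\bigr]^{1/q}.
\]
Average over $(\alpha,\beta,F)$, using Jensen's inequality on the right. Given $\alpha$, the events $c\in F$ are independent, have probabilities $m_c(\alpha_c)/\nu_c(\alpha_c)$, and are independent of the random extension of $\alpha$. So the left side averages to the left side of the lemma. The same reasoning, given $\beta$, applies to the right side.
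\end{proof}

\begin{lemma}[Sprinkling]\label{lem:sprinkle}
Let $\nu$ be a product distribution on the base of a $q$-stable tower. Suppose that weights $w_c(z)\ge0$ satisfy
\[
\sum_z\nu_c(z)\max\{w_c(z),w_c(z)^q\}\le1\qquad\text{for every base variable }c.
\]
Then $\E_\nu\bigl[\prod_{c\in B(\tau)}w_c(\tau_c)\bigr]\le1$.
\end{lemma}

\begin{proof}
By hypothesis there is a probability distribution $\pi_c$ with $\pi_c\ge\nu_c\max\{w_c,w_c^q\}$ pointwise. Put $m_c=\nu_c\min\{1,w_c\}$, which is at most both $\nu_c$ and $\pi_c$. Apply Lemma~\ref{lem:thin} with $f(\tau)=\prod_{c\in B(\tau)}\max\{1,w_c(\tau_c)\}$. The left side is the expectation that we want to bound. On the right side, each $c\in B(\tau)$ contributes the factor
\[
\max\{1,w_c\}^q\cdot\frac{\nu_c\min\{1,w_c\}}{\pi_c}=\frac{\nu_c\max\{w_c,w_c^q\}}{\pi_c}\le1.\qedhere
\]
\end{proof}

\paragraph{A single sampler.}
The only property of collision distributions that we need is the following.

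\begin{lemma}\label{lem:single}
Let $g,g'$ be functions on $X$ that agree on a subset $Y$. Let $\nu=\Col_r(g)$ and $\pi=\Col_r(g')$, where $r\ge2$. Let $Z$ be the set of $z\in Y^r$ with $\nu(z)>0$. Then $\pi(z)>0$ for all $z\in Z$, and
\[
\sum_{z\in Z}\nu(z)\max\Bigl\{1,\frac{\nu(z)}{\pi(z)}\Bigr\}^{1/(r-1)}\le1.
\]
\end{lemma}

\begin{proof}
For a label $y$, let $b_y$ and $b'_y$ be the sizes of its fibers under $g$ and $g'$. Let $a_y$ be the size of the part of either fiber inside $Y$, so $a_y\le\min\{b_y,b'_y\}$. Exactly $a_y^r$ tuples of $Z$ have label $y$. Each has $\nu(z)=1/(|X|b_y^{r-1})$ and $\pi(z)=1/(|X|(b'_y)^{r-1})>0$. The sum is therefore
\[
\sum_{y:\,a_y>0}\frac{a_y^r}{|X|\,b_y^{r-1}}\max\Bigl\{1,\frac{b'_y}{b_y}\Bigr\}
\ \le\ \sum_{y:\,a_y>0}\frac{a_y}{|X|}\cdot\frac{b'_y}{a_y}\ \le\ 1.\qedhere
\]
\end{proof}

\paragraph{The induction.}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
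If $D=0$, then $\alpha$ determines the trace. When $\beta$ agrees with this trace, $\beta$ reaches the same leaf. So the tower is $1$-stable.

Let $D\ge1$, and fix a closed tree, base assignments $\alpha,\beta$, and $f\ge0$. Regard $W=V_0\cup V_1$ as the base of a tower of height $D-1$. The tree is still closed for this shorter tower, which by induction is $q$-stable with $q=r^{2^{D-1}-1}$.

Let $\nu$ and $\pi$ be the distributions on $W$ induced by the random extensions of $\alpha$ and $\beta$. Both are product distributions. For $c\in V_0$, the factors are point masses at $\alpha_c$ and $\beta_c$. For $J\in V_1$, they are $\Col_{r_J}(g_J^\alpha)$ and $\Col_{r_J}(g_J^\beta)$. Thus $\E_\alpha$ and $\E_\beta$ in the original tower equal $\E_\nu$ and $\E_\pi$ in the shorter one.

\emph{Shared values.}
For $c\in V_0$, call a value $z$ \emph{shared} if $z=\alpha_c=\beta_c$. For $J\in V_1$, let $Y_J$ be the set of $x$ such that $T_{J,x}$, run on $\alpha$, reads only variables on which $\alpha$ and $\beta$ agree. The functions $g_J^\alpha$ and $g_J^\beta$ agree on $Y_J$. Call a value $z$ of $J$ \emph{shared} if $z\in Y_J^{r_J}$ and $\nu_J(z)>0$. For $c\in W$ and shared $z$, put
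\[
R_c(z)=\max\{1,\nu_c(z)/\pi_c(z)\}.
\]
We claim that
\begin{equation}\label{eq:moment}
\sum_{z\text{ shared}}\nu_c(z)R_c(z)^{1/(r-1)}\le1\qquad\text{for every }c\in W.
\end{equation}
For $c\in V_0$ the sum is $0$ or $1$. For $c\in V_1$ the claim follows from Lemma~\ref{lem:single}, because $R_c\ge1$ and $r_c\le r$.

Let $\mathcal S$ be the event that every variable of $W$ assigned by $\tau$ has a shared value. On $\mathcal S$, let $R(\tau)$ be the product of $R_c(\tau_c)$ over these variables. Off $\mathcal S$, let $R(\tau)=1$.

Suppose that $\tau$ arises from the random extension of $\alpha$, and that $\alpha,\beta$ agree on all variables of $V_0$ assigned by $\tau$. Then $\mathcal S$ holds. Indeed, if $\tau$ gives the value $(x_1,\dots,x_{r_J})$ to $J\in V_1$, then by closedness it contains every variable read by each $T_{J,x_i}$, so each $x_i$ lies in $Y_J$. It therefore suffices to bound $\E_\nu[f\one_{\mathcal S}]$.

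\emph{Two estimates in the shorter tower.}
Let $m_c=\min\{\nu_c,\pi_c\}$ on shared values and $m_c=0$ on the others. On shared values, $m_c/\nu_c=1/R_c$. Since $m_c/\pi_c\le1$, Lemma~\ref{lem:thin} gives, for every function $\varphi\ge0$ on traces,
\begin{equation}\label{eq:first}
\E_\nu\bigl[\varphi\,R^{-1}\one_{\mathcal S}\bigr]\le\E_\pi[\varphi^q]^{1/q}.
\end{equation}
Next, put $\theta=1+(r-1)q$. Let $w_c=R_c^{1/(\theta-1)}$ on shared values and $w_c=0$ on the others. On shared values, $\max\{w_c,w_c^q\}=R_c^{1/(r-1)}$. So \eqref{eq:moment} is exactly the hypothesis of Lemma~\ref{lem:sprinkle}, and we obtain
\begin{equation}\label{eq:second}
\E_\nu\bigl[R^{1/(\theta-1)}\one_{\mathcal S}\bigr]\le1.
\end{equation}

\emph{Combining them.}
Apply H\"older's inequality, then \eqref{eq:first} with $\varphi=f^\theta$, and \eqref{eq:second}:
\begin{align*}
\E_\nu[f\one_{\mathcal S}]
&=\E_\nu\Bigl[\bigl(f^\theta R^{-1}\bigr)^{1/\theta}\bigl(R^{1/(\theta-1)}\bigr)^{1-1/\theta}\one_{\mathcal S}\Bigr]\\
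&\le\E_\nu\bigl[f^\theta R^{-1}\one_{\mathcal S}\bigr]^{1/\theta}\cdot\E_\nu\bigl[R^{1/(\theta-1)}\one_{\mathcal S}\bigr]^{1-1/\theta}
\ \le\ \E_\pi\bigl[f^{\theta q}\bigr]^{1/(\theta q)}.
\end{align*}
Hence the original tower is $\theta q$-stable, and $\theta q\le rq^2=r^{2^D-1}$.
\end{proof}

\paragraph{A Chernoff bound.}

\begin{corollary}\label{cor:chernoff}
Consider a tower of height $D$ and arity $r$ whose base variables are independent. Suppose each base variable has a set of \emph{marked} values of probability at most $p>0$. Take a closed tree whose traces assign at most $L\ge1$ base variables, where $2Lp\le1$. Then for $q\ge r^{2^D-1}$ and every $u\ge0$,
\[
\Pr[\,\tau\text{ gives marked values to at least $u$ base variables}\,]\le2\,(2Lp)^{u/q}.
\]
\end{corollary}

\begin{proof}
Give weight $\lambda=(2Lp)^{-1/q}\ge1$ to marked values and weight $1-\frac1{2L}$ to the others. The hypothesis of Lemma~\ref{lem:sprinkle} holds, since $p\lambda^q+1-\frac1{2L}=1$. On the event in question, the product of the weights is at least $\lambda^u(1-\frac1{2L})^L\ge\lambda^u/2$. Markov's inequality finishes the proof.
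\end{proof}

For $D=1$ we may take $q=r$. A union bound over hash values then shows that one level of samplers finds an $(r+1)$-collision in a random function with $n$-bit outputs with probability at most $2(2L)^{1+1/r}2^{-n/r}$. This is the threshold that appears in the black-box separation of \cite{MZ25}.

\section{Structure of the Pecking Order Relative to the Oracle}\label{sec:structure}

Fix an admissible $r$ and a constant $D\ge1$, and put
\[
S=n^{2^D},\qquad q=r(S)^{2^D}.
\]
Let $V_0$ be the set of hash entries $H(k,x)$ with $|k|=n$ and $|x|\le S$. We first show that the part of $\cO_r$ within reach of a size-$S$ circuit is a tower over $V_0$.

\begin{lemma}\label{lem:preimages}
Let $n$ be sufficiently large, and fix a target $v_k\in\B^n$ for each key $k\in\B^n$. Consider a deterministic algorithm that makes at most $2S^2$ queries to $\cO_r$, each of which has length at most $S$ or lies in $V_0$. The probability that it queries at least $u$ distinct entries of $V_0$ satisfying $H(k,x)=v_k$ is at most $2\cdot2^{-nu/(2q)}$.
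\end{lemma}

\begin{proof}
Condition on all hash entries outside $V_0$, and on all collision entries whose circuit has size less than $n$. Call these entries \emph{frozen}. A circuit of size less than $n$ can query only frozen entries. So after conditioning, the entries of $V_0$ are still independent and uniform, and the other collision entries still have fresh randomness.

For $1\le j\le D$, let $V_j$ consist of the entries $\mathsf{Sample}(C,\rho)$ with
\[
n^{2^{j-1}}\le|C|<n^{2^j}.
\]
If such a circuit $C$ queries $\mathsf{Sample}(C',\rho')$, then $|C'|^2\le|C|$, so $|C'|<n^{2^{j-1}}$. Hence, on each input, $C$ is a decision tree of depth at most $S$ over $V_0\cup\dots\cup V_{j-1}$, with the frozen entries as constants. Thus $V_0,\dots,V_D$ form a tower of height $D$ and arity $r(S)$, and $\cO_r$ restricted to them is the random extension of a uniform base assignment. The tower contains every non-frozen entry that the algorithm can query.

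Close the decision tree of the algorithm. A variable above the base triggers at most $r(S)\cdot S\le S^2$ queries to lower levels. So each trace assigns at most $L=2S^{2D+2}$ base variables. Mark the value $v_k$ of each variable $H(k,x)$, so that $p=2^{-n}$. For large $n$ we have $2Lp\le2^{-n/2}$, and Corollary~\ref{cor:chernoff} gives the bound.
\end{proof}

A circuit can always have collisions for a few keys hard-wired. The next theorem says that it can do little more.

\begin{theorem}\label{thm:hard}
With probability $1$ over $\cO_r$, the following holds for every constant $D\ge1$ and all large $n$. Every oracle circuit of size at most $S$ outputs an $8q$-collision of $h_k$, on input $k$, for fewer than $S$ keys $k\in\B^n$.
\end{theorem}

\begin{proof}
Fix a circuit $A$, padded to size $S$. Fix also $S$ distinct keys and a target $v_k$ for each of them; the targets of the other keys are arbitrary. Consider the algorithm that runs $A$ on each chosen key $k$ and evaluates $h_k$ on the strings that $A$ outputs. It makes at most $2S^2$ queries of the kind allowed in Lemma~\ref{lem:preimages}.

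If, for each chosen key, $A$ outputs $8q$ distinct preimages of $v_k$, then this algorithm queries at least $8qS$ distinct entries that hit their targets. By Lemma~\ref{lem:preimages}, this has probability at most $2\cdot2^{-4nS}$.

There are at most $2^S$ circuits, $2^{nS}$ choices of keys, and $2^{nS}$ choices of targets. So the statement fails for a given large $n$ with probability at most $2^{1+S-2nS}\le2^{-n}$. Apply the Borel--Cantelli lemma for each $D$.
\end{proof}

\pecking*

\begin{proof}
Take an oracle $\cO_r$ for which Lemmas~\ref{lem:sample}--\ref{lem:easy} and Theorem~\ref{thm:hard} hold. The first part is Lemma~\ref{lem:easy}.

For the second part, suppose that $t(n)<r(n^a)^a$ for some $a$ and infinitely many $n$. On those $n$, Lemma~\ref{lem:easy} with $c=1$ finds a $t$-collision for every key of any candidate family. So there is no $t$-MCRH.

Conversely, suppose that for every $a$ we have $t(n)\ge r(n^a)^a$ for all large $n$. Consider the family $h_k$ with uniform $k\in\B^n$, restricted to any polynomial input length $m(n)\ge n+\log t(n)$. Given a polynomial-size adversary, choose $D$ so that its size is at most $S$ for large $n$. Taking $a=2^D+3$ shows that $t(n)\ge8q$ for large $n$. Listing only the first $8q$ strings of its output and applying Theorem~\ref{thm:hard}, we see that the adversary succeeds with probability less than $S2^{-n}$. This is negligible.
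\end{proof}

\minihash*

\begin{proof}
Take $r=2$. The first part follows from Lemmas~\ref{lem:sample} and~\ref{lem:easy}. These lemmas apply to every circuit, so they break every candidate family on all large input lengths, even a non-uniform one. For the second part, $r(n^a)^a=2^a$ is a constant, so the preceding proof applies whenever $t(n)\to\infty$.
\end{proof}

\section{Relationship to Other Primitives}\label{sec:other}

In the first two subsections the oracle is $\cO_2$.

\subsection{Keyless Hash Functions}

For a hash function with no key, advice can contain collisions. The requirement of \cite{BKP18} is that an adversary cannot find many more colliding inputs than its advice can describe. The function $h_{0^n}$ meets this requirement.

\begin{theorem}
With probability $1$, for every randomized oracle machine $A$ running in time $\poly(n)$ there is a constant $K$ with the following property. For all large $n$ and every advice string $z$, the machine $A(1^n,z)$ outputs a $K(|z|+1)$-collision of $h_{0^n}$ with probability at most $2^{-n}$.
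\end{theorem}

\begin{proof}
Choose $D$ so that $A$ runs in time at most $S$, and let $K=6q$. Fix the coins of $A$, the advice $z$, and a target value. By Lemma~\ref{lem:preimages}, $A$ outputs $2q(|z|+3)\le K(|z|+1)$ distinct preimages of the target with probability at most $2\cdot2^{-n(|z|+3)}$. The sum over all targets and all $z$ is at most $2^{2-2n}$.

By Markov's inequality, with probability at least $1-2^{2-n}$ over the oracle, at most a $2^{-n}$ fraction of coin strings succeed for any $z$ at all. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Commitments and Statistical Zero Knowledge}

\begin{corollary}
Relative to $\cO_2$, with probability $1$, constant-round statistically hiding commitments exist, two-message ones do not, and $\cls{SZK}\subseteq\cls{BPP}$.
\end{corollary}

\begin{proof}
An $n$-MCRH from $2n$ bits to $n$ bits yields constant-round statistically hiding commitments \cite{BDRV18,KNY18}. A two-message statistically hiding commitment yields a distributional CRH \cite{BHKY19}. Both implications are black-box and so relativize. The first two claims now follow from Theorem~\ref{thm:minihash}.

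The last claim uses a known connection with collision sampling \cite{KY18}. The following problem is complete for \cls{SZK} relative to any oracle \cite{SV03}: given circuits $C_0,C_1$, decide whether the distance $\Delta$ between their output distributions $p_0,p_1$ is at least $2/3$ or at most $1/3$. Sample a collision $((b,x),(b',x'))$ of the map $(b,x)\mapsto C_b(x)$. Then
\[
\Pr[b=b']=\frac12+\frac14\sum_y\frac{(p_0(y)-p_1(y))^2}{p_0(y)+p_1(y)}\in\Bigl[\frac{1+\Delta^2}2,\frac{1+\Delta}2\Bigr].
\]
This is at least $13/18$ in the first case and at most $12/18$ in the second, so repeated use of Lemma~\ref{lem:sample} decides the problem.
\end{proof}

\subsection{Nearly Exponential Security}

\subexp*

\begin{proof}
Modify $\cO_2$ so that, for a circuit of size $s$, the string $\rho$ has length $\max\{2s^2,2^{\lceil\log s\rceil^2}\}$. The proof of Lemma~\ref{lem:sample} still applies, and one query now takes time $2^{O(\log^2s)}$.

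Fix a rational $\delta<1$ and let $S=2^{\lceil n^\delta\rceil}$. Let $D$ be the least integer with $(\log n)^{2^D}\ge n$, so that $2^D\le2\log n/\log\log n$. In the proof of Lemma~\ref{lem:preimages}, let $V_j$ consist of the collision entries with
\[
|C|\le S\qquad\text{and}\qquad(\log n)^{2^{j-1}}\le\log|C|<(\log n)^{2^j}.
\]
If $C$ queries an entry with circuit $C'$, then $(\log|C'|)^2\le\log|C|$. So these sets again form a tower of height $D$ containing every non-frozen entry that can be queried.

We may take $q=2^{2^D}\le n^{2/\log\log n}$, so $8q\le n$ for large $n$. Also $L=2S^{2D+2}=2^{o(n)}$, so $2Lp\le2^{-n/2}$ for large $n$. The proofs of Lemma~\ref{lem:preimages} and Theorem~\ref{thm:hard} use nothing else about $S$, $D$, and $q$. Hence, with probability $1$, for all large $n$ every circuit of size $S$ finds an $n$-collision for fewer than $S\le2^{n/2}$ of the $2^n$ keys.
\end{proof}

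\end{document}
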